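\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\prob}{{\rm \bf P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\calA}{{\cal A}}
\newcommand{\calB}{{\cal B}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Optimal Partial Fairness from Lotteries with Biased Coins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a lottery, based on products of centered biased coins, that cancels the effect of revealing an outcome too early.
We use it to show that every finite functionality of a fixed number of players, with private inputs and private outputs,
can be computed in $r$ rounds with security error $O(1/r)$, against any number of corrupted players.
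The rate is optimal. The protocol assumes one-way functions and constant-round secure computation with identifiable abort.
\end{abstract}

\noindent
\textbf{Keywords:} Secure multiparty computation, partial fairness, dishonest majority, jointly controlled lotteries, biased coins.

\noindent
\textbf{JEL Classification Numbers:} C72, D82.

\section{Introduction}

Auctions, elections, and mediated games rely on a trusted party, who collects private inputs and hands out the results.
A cryptographic protocol can take the place of this party, but without an honest majority it cannot always do so perfectly.
For example, when two players compute the xor of their bits, one of them may learn the result first and leave if he dislikes it.
Cleve (1986) proved that in every $r$-round protocol for this task some player can shift the distribution of the other's output by $\Omega(1/r)$.

Gordon and Katz (2012) therefore proposed to measure how far a protocol is from the trusted party.
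A protocol has \emph{error} $\ep$ if every attack on it can be reproduced, up to $\ep$, by an adversary who merely chooses the inputs of the corrupted players and receives their outputs.
This notion is called \emph{partial fairness}, or $1/p$-security.
They showed that every finite two-player functionality can be computed with error $O(1/r)$, and asked what happens with more players.
Beimel, Lindell, Omri, and Orlov (2011) obtained the rate $O(1/r)$ for finite deterministic functionalities of $n$ players, provided fewer than $2n/3$ of them are corrupted.
For an arbitrary number of corruptions, their protocol needs a number of rounds that is a polynomial of degree $2^{O(n)}$ in $1/\ep$.
To the best of our knowledge, the optimal rate has remained open even for three players, two of whom are corrupted.

We settle this problem. For every fixed $n$, every finite $n$-player functionality can be computed with error $O(1/r)$ against any number of corruptions.
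The functionality may be randomized, and may give different outputs to different players.
The constant in the bound is polynomial in the size of the functionality.
By Cleve's theorem, no better rate holds for all functionalities.

Like earlier protocols, ours gives each coalition a secret backup value, to be used if all other players leave.
The backups are fake until a secret random stage, and are equal to the true output from that stage on.
When the surviving coalition may itself have a dishonest majority, it has to run a protocol of its own, and for that it must know whether its backup is final.
Yet if coalitions are told this, then a coalition of corrupted players detects the secret stage.
The natural remedy is to declare a fake backup final with some probability $\alpha$.
These false alarms contribute an error of order $\alpha$, while hiding the secret stage requires $r$ to exceed a power of $1/\alpha$.
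The resulting error is far larger than $1/r$.

We keep $\alpha$ constant and cancel the effect of the false alarms exactly.
The construction resembles the jointly controlled lotteries of Solan, Solan, and Solan (2018).
They score two biased coins by the product of the centered outcomes, which has mean zero as long as one of the coins is honest.
They also split a distribution along such a product until one branch reaches the boundary of the simplex, without letting either coin alone affect the mean.
We attach a biased coin to every coalition, and split the joint distribution of the backups into two branches.
One branch is a Dirac measure, and corresponds to the false alarm.
The other is a lottery whose density is a sum of products of centered coins.
Whichever coalitions the adversary controls, averaging over the remaining coins turns this lottery into ``independent backups minus a false alarm.''

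The result leaves two natural questions.
\begin{itemize}
\item
Our constant is a polynomial in the size of the functionality, whose degree we bound by $2^{n^2}$. What is the correct degree?
Some dependence on $n$ is unavoidable; see Beimel, Haitner, Makriyannis, and Omri (2018).
\item
We consider static corruptions, and our simulator rewinds the adversary. Can the same rate be attained against adaptive corruptions?
\end{itemize}

The special case of coin flipping, in which there are no inputs, has a large literature.
The rate $O(1/r)$ was obtained by Moran, Naor, and Segev (2016) for two players, and by Beimel, Omri, and Orlov (2010) for fewer than $2n/3$ corruptions.
Haitner and Tsfadia (2017) and Alon and Omri (2016) reached it up to logarithmic factors for three players and for fewer than $3n/4$ corruptions, respectively.
For any number of corruptions, Buchbinder, Haitner, Levi, and Tsfadia (2017) obtained $O(\sqrt{\log r}/r)$ when $n=3$,
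and $r^{-1/2-1/(2^{n-1}-2)}$, up to a logarithmic factor, for larger fixed $n$.
Our theorem covers this case too, but its subject is functionalities with inputs.
There it is not enough to control the distribution of the output: all that the adversary learns about the honest inputs must be explained by a single query to the trusted party.
Ball, Christ, Dodis, and Garg (2026) avoid Cleve's bound for coin flipping by using delay functions; we make no timing assumption of this kind.

Several ingredients are borrowed.
The secret stage is taken from Gordon, Hazay, Katz, and Lindell (2011) and Moran, Naor, and Segev (2016), and we bound the probability of guessing it as Gordon and Katz (2012) do.
Backups for all coalitions, and their implementation by signed shares, come from Beimel, Omri, and Orlov (2010) and Beimel, Lindell, Omri, and Orlov (2011).
The latter paper also treats functionalities with a large domain and a small range, which we do not.
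Haitner and Tsfadia (2017) draw many backups from one hidden sample, as we do.
The inversion of noise in our lottery is that of randomized response (Warner, 1965).
Absorbing a small signed correction into a simulator of full support is familiar from the study of complete fairness for two players; see Asharov, Beimel, Makriyannis, and Omri (2015) and Daza and Makriyannis (2017).

Section~\ref{section:mechanism} presents the lottery and uses it to build a mechanism in an idealized model, with no computational assumptions.
Section~\ref{section:protocol} turns the mechanism into a protocol.

\section{Fair Mechanisms with Biased Coins}
\label{section:mechanism}

A \emph{signed measure} on a finite set is a real function on that set, and its \emph{mass} is the sum of its values.
The Dirac measure at $w$ is denoted by $\delta_w$.

Let $S$ and $\Lambda$ be finite sets. For each $L\in\Lambda$ let $\varphi_L$ be a probability distribution on $S$, which we view as a biased coin.
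Let $\calA\subseteq\Lambda$. A \emph{noisy copy} of $\theta\in S^\calA$ is a random vector $s\in S^\calA$ with independent coordinates,
where $s_L$ equals $\theta_L$ with probability $\frac12$ and is drawn from $\varphi_L$ otherwise.
Denote its distribution by $N(\cdot\mid\theta)$.
For $w\in S$, let $w_\calA\in S^\calA$ be the vector all of whose coordinates are $w$, and define
\[
\Phi_\calA(\theta):=\prod_{L\in\calA}\varphi_L(\theta_L),
\qquad
D^w_\calA(\theta):=\prod_{L\in\calA}(2\delta_w-\varphi_L)(\theta_L).
\]
Empty products equal 1.
When $\varphi_L(w)>0$, the score $Z_L:=\one_{\{\theta_L=w\}}/\varphi_L(w)-1$ has mean zero under $\varphi_L$, and
\[ D^w_\calA=\Phi_\calA\cdot\prod_{L\in\calA}(1+2Z_L). \]
For two coins, $Z_1Z_2$ is a multiple of the score used by Solan, Solan, and Solan (2018).

\begin{theorem}
\label{theorem:lottery}
Let $w\in S$, and let $\alpha\in(0,1)$ and $\gamma$ satisfy $\alpha\leq\gamma\leq\prod_{L\in\Lambda}(\varphi_L(w)/2)$. Set
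\[ \mu^w:=\frac{\Phi_\Lambda-\alpha D^w_\Lambda}{1-\alpha}. \]
The following hold for all disjoint sets $\calA,\calB\subseteq\Lambda$.
\begin{itemize}
\item[(L.1)] $D^w_\calA$ has mass 1 and $|D^w_\calA|\leq\Phi_\calA/\gamma$. In particular, $\mu^w$ is a probability distribution.
\item[(L.2)] $\sum_\vartheta\Phi_\calA(\vartheta)N(\cdot\mid\vartheta)=\Phi_\calA$ and $\sum_\vartheta D^w_\calA(\vartheta)N(\cdot\mid\vartheta)=\delta_{w_\calA}$.
\item[(L.3)] If $\theta$ is drawn from $\mu^w$ and $s_\calB$ is a noisy copy of $\theta_\calB$, then
\[ (1-\alpha)\,\prob(\theta_\calA=\vartheta,\ s_\calB=s)=\Phi_\calA(\vartheta)\Phi_\calB(s)-\alpha D^w_\calA(\vartheta)\one_{\{s=w_\calB\}}. \]
\item[(L.4)] $N(w_\calA\mid\vartheta)\geq\gamma$ for every $\vartheta\in S^\calA$.
\end{itemize}
\end{theorem}

\begin{proof}
The signed measure $2\delta_w-\varphi_L$ has mass 1, and its absolute value is at most $(2/\varphi_L(w))\varphi_L$.
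Taking products gives (L.1).
In coordinate $L$, the noise maps a signed measure $\nu$ of mass 1 to $\frac12\nu+\frac12\varphi_L$.
It thus fixes $\varphi_L$ and maps $2\delta_w-\varphi_L$ to $\delta_w$, which gives (L.2).
For (L.3), take each of the product measures $\Phi_\Lambda$ and $D^w_\Lambda$, sum over the coordinates outside $\calA\cup\calB$, and apply (L.2) to the coordinates in $\calB$.
Finally, coordinate $L$ of a noisy copy equals $w$ with probability at least $\varphi_L(w)/2$, which gives (L.4).
\end{proof}

\bigskip

We turn to computation. Let $I$ be a set of $n\geq2$ players. Player $i$ has a finite input set $X_i$.
Write $X_L:=\times_{i\in L}X_i$ and $X:=X_I$.
In this section a \emph{functionality} $f$ assigns to each $x\in X$ a distribution $f(\cdot\mid x)$ on a finite set $W$, and all players are to receive the same output. Set
\[ \lambda:=\frac{1}{|X|}\min\{f(w\mid x)\colon f(w\mid x)>0\}. \]
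An adversary controls a set $C\subsetneq I$ of \emph{corrupted} players. The players in $H:=I\setminus C$ are \emph{honest}.

\begin{definition}
A \emph{mechanism} is run by a device that stores values in \emph{boxes}, each owned by a nonempty coalition.
The device maintains a set $K$ of \emph{active} players, initially $I$, and performs a sequence of \emph{calls}.
\begin{itemize}
\item In a call, the device applies a randomized rule to the contents of boxes owned by subsets of $K$, and possibly to inputs that the active players submit.
The result is a \emph{proposal} of new contents for some boxes owned by subsets of $K$.
\item The adversary sees the proposed contents of the boxes whose owners are subsets of $C$.
\item The adversary either \emph{approves} the proposal, which is then stored, or \emph{vetoes} it in the name of a player $j\in K\cap C$.
After a veto the proposal is discarded and $j$ is removed from $K$.
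\end{itemize}
The rule used in each call, and the time of termination, are determined by the past approvals and vetoes.
At termination, each honest player outputs the content of a box that he alone owns.
\end{definition}

The \emph{view} of the adversary consists of his random tape, the inputs he has submitted, the contents he has seen, and his decisions. Note that $H\subseteq K$ at all times.

\begin{definition}
A \emph{simulator} chooses $y\in X_C$ at random, receives an output $w$ drawn from $f(\cdot\mid x_H,y)$, and produces a view. It is not told $x_H$.
A mechanism \emph{implements $f$ with error $\ep$} if the honest players always have a common output, and for every $C$ and every adversary there is a simulator with the following property.
For every $x_H\in X_H$, the joint distribution of the final view and the output in the mechanism is within total variation distance $\ep$ of the joint distribution of the simulated view and $w$.
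\end{definition}

\begin{theorem}
\label{theorem:mechanism}
For every functionality $f$ and every integer $T\geq2$ there is a mechanism with at most $n(T+1)$ calls that implements $f$ with error
\[ \frac{2n\,(2/\lambda)^{2^{n^2}}}{T}. \]
If $n$ is fixed and the probabilities in $f$ are rational, then the mechanism and the simulator use only rational probabilities, and take a number of steps that is polynomial in $T$ and in the length of the table of $f$ and $1/\lambda$.
The simulator uses the adversary as a subroutine.
\end{theorem}

We first describe the mechanism. Set $\alpha_1:=1$, and for $k=2,\ldots,n$ set
\[ \gamma_k:=\prod_{j=1}^{k-1}\left(\frac{\lambda\alpha_j}{2}\right)^{\binom kj},\qquad \alpha_k:=\lambda\alpha_{k-1}\gamma_k. \]
Both sequences are decreasing.
The numbers $b_k:=\log(2/(\lambda\alpha_k))$ satisfy $\log(1/\gamma_k)\leq(2^k-2)b_{k-1}$, and hence $b_k\leq2^kb_{k-1}$. Consequently,
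\begin{equation}
\label{equ:gamma}
1/\gamma_n\leq(2/\lambda)^{2^{n^2}}.
\end{equation}

Let $S:=W\cup\{\bot\}$, where $\bot$ means that no output has been fixed.
For a nonempty coalition $L$ with inputs $x_L$, let $f_L$ be the average of the distributions $f(\cdot\mid x_L,z)$ over $z\in X_{I\setminus L}$. The coin of $L$ is
\[ \varphi_L:=\alpha_{|L|}f_L+(1-\alpha_{|L|})\delta_\bot. \]
It depends only on $x_L$. By the definition of $\lambda$,
\begin{equation}
\label{equ:support}
\varphi_L(w)\geq\lambda\alpha_{|L|}\quad\hbox{whenever $f(w\mid x')>0$ for some $x'\in X$ with $x'_L=x_L$.}
\end{equation}

\begin{itemize}
\item[(M.1)]
In the \emph{registration} call each active player $i$ submits an input $x_i$, which is proposed for a box owned by $\{i\}$.
For every nonempty $L\subseteq K$, an independent draw from $\varphi_L$ is proposed for a box $\sigma_L$ owned by $L$, called the \emph{backup} of $L$.
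The call is repeated until it is approved. A \emph{phase} with the current active set then begins.
\item[(M.2)]
If a phase begins with $K=\{i\}$, the mechanism terminates and player $i$ outputs $\sigma_{\{i\}}$.
Otherwise the phase consists of up to $T$ calls, which we term \emph{stages}.
Let $\Lambda$ be the set of nonempty proper subsets of $K$.
\item[(M.3)]
In stage 1 the device reads $\sigma_K$.
If $\sigma_K=w\in W$, the phase is \emph{closed}, with \emph{target} $w$.
If $\sigma_K=\bot$, the phase is \emph{open}.
In that case the device draws a target $w$ from $f_K$, a vector $\theta\in S^\Lambda$ from the lottery $\mu^w$ with $\alpha=\alpha_{|K|}$, and an independent uniform $\tau\in\{2,\ldots,T\}$.
These data are kept in a box owned by $K$.
\item[(M.4)]
In stage $t=1,\ldots,T$ the device proposes new backups $(\sigma_L)_{L\in\Lambda}$.
If the phase is open and $t<\tau$, it proposes a new noisy copy of $\theta$. Otherwise it proposes $w_\Lambda$.
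\item[(M.5)]
A veto in the name of $j$ ends the phase, and a phase with active set $K\setminus\{j\}$ begins.
If all $T$ stages are approved, the mechanism terminates and each active player $i$ outputs $\sigma_{\{i\}}$.
\end{itemize}

By Eq.~\eqref{equ:support}, the hypothesis of Theorem~\ref{theorem:lottery} holds in (M.3) with $\gamma=\gamma_{|K|}$.
Since $\alpha_1=1$ and $\mu^w$ vanishes wherever $\Phi_\Lambda$ does, the backup of a single player is never $\bot$.
There are at most $n$ registration calls and at most $n-1$ phases with two or more players.
The honest players have a common output: either there is only one of them, or the last phase is completed and they all output its target.

\bigskip

\begin{proof}[Proof of Theorem~\ref{theorem:mechanism}]
Fix $C$ and an adversary. The simulator starts by drawing the adversary's random tape, so we may assume that the adversary is deterministic.
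For a phase with active set $K$, denote
\[ \calA:=\{L\colon\emptyset\neq L\subseteq K\cap C\},\qquad \calB:=\{L\colon H\subseteq L\subsetneq K\}. \]
These are disjoint subsets of $\Lambda$.
In each stage the adversary sees the coordinates of the proposal that lie in $\calA$, and nothing else.

\medskip
\noindent\textbf{Step 1: The adversary rarely vetoes stage $\tau$.}

Consider an open phase with $|K|=k$, and condition on the past, on $w$, and on $\theta$.
Let $p_t$ be the probability that the adversary's first veto occurs in stage $t$, if he is shown independent noisy copies of $\theta_\calA$ in all stages.
Let $p'_t$ be the same probability when in stage $t$ he is shown $w_\calA$ instead.
By (L.4), $p_t\geq\gamma_kp'_t$. The probability that he vetoes stage $\tau$ is therefore
\[ \frac1{T-1}\sum_{t=2}^Tp'_t\leq\frac{1}{\gamma_k(T-1)}\leq\frac{2}{\gamma_nT}. \]

Define the \emph{modified mechanism} as follows: just before stage $\tau$ of an open phase, all backups $(\sigma_L)_{L\in\Lambda}$ are overwritten by the target, and the adversary is not told.
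When the two mechanisms are run with the same randomness, they yield the same view and output, unless stage $\tau$ of some open phase is vetoed.
Their distance is thus at most $2(n-1)/(\gamma_nT)$.
From now on we study the modified mechanism, and show that it can be simulated exactly.

\medskip
\noindent\textbf{Step 2: A recursive formula for the view and the output.}

For a view $e$ that follows registration and for $w\in W$, let $v_e(w)$ be the final view that extends $e$ when every value shown to the adversary after $e$ is $w$.

Let $g$ be a view at which a phase with active set $K$ begins.
Given $g$ and $x_H$, the distribution of the final view and the output depends on the stored backups only through $(\sigma_L)_{H\subseteq L\subseteq K}$.
If these backups all equal $w$, then every phase with two or more players from this point on is closed with target $w$, so the final view is $v_g(w)$ and the output is $w$.
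Denote by $R_g$ the distribution of the final view and the output when these backups are instead drawn independently from the coins $\varphi_L$.
This distribution depends on $x_H$.

Assume that $k:=|K|\geq2$, and write $\alpha:=\alpha_k$. We express $R_g$ in terms of later phases.
For $\vartheta\in S^\calA$ consider the following experiment.
Draw $\tau$ uniformly from $\{2,\ldots,T\}$.
Starting at $g$, show the adversary independent noisy copies of $\vartheta$, and stop at his first veto or after stage $\tau-1$, whichever comes first.
Call the resulting view the \emph{exit}, and denote its distribution by $P_\vartheta$.
Let $E_1$ be the set of exits that end with a veto in stage 1, let $E_2$ be the set of those that end with a veto in a later stage, and let $E_3$ be the set of those with no veto in this phase. Define
\[ m(e):=\sum_\vartheta\Phi_\calA(\vartheta)P_\vartheta(e),\qquad d_w(e):=\sum_\vartheta D^w_\calA(\vartheta)P_\vartheta(e). \]
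Let $a(w):=1$ if the adversary approves $w_\calA$ in stage 1, and $a(w):=0$ otherwise.
None of $m$, $d_w$, and $a$ depends on $x_H$.
Since $P_\vartheta(E_2\cup E_3)$ is the probability that a noisy copy of $\vartheta$ is approved in stage 1, (L.2) implies that
\begin{equation}
\label{equ:cancel}
\sum_{e\in E_2\cup E_3}d_w(e)=a(w).
\end{equation}

Under $R_g$ the target $w$ has distribution $f_K$, and, independently of it, the phase is closed with probability $\alpha$.
Both are independent of the old backups $\sigma_\calB$. There are four cases.
\begin{itemize}
\item
\emph{Stage 1 is vetoed.}
Apply (L.3) with $\emptyset$ and $\calA$ in place of $\calA$ and $\calB$.
Given $w$, the vector that the adversary sees in stage 1 has distribution
\[ \alpha\delta_{w_\calA}+(\Phi_\calA-\alpha\delta_{w_\calA})=\Phi_\calA. \]
By (L.2), each $e\in E_1$ therefore has probability $m(e)$.
The old backups remain in place and are independent of $e$, so the continuation has distribution $R_e$.
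\item
\emph{The phase is closed and stage 1 is approved.}
This occurs together with target $w$ with probability $\alpha f_K(w)a(w)$. The result is $(v_g(w),w)$.
\item
\emph{The phase is open and its exit is $e\in E_2$.}
The stored backups $\sigma_\calB$ were proposed in the stage before the veto.
They form a noisy copy of $\theta_\calB$ which, given $\theta$, is independent of $\tau$ and of all the noisy copies shown to the adversary.
By (L.3), this case occurs together with target $w$ and $\sigma_\calB=s$ with probability
\[ f_K(w)\left(m(e)\Phi_\calB(s)-\alpha d_w(e)\one_{\{s=w_\calB\}}\right). \]
The distribution of the continuation is linear in that of $\sigma_\calB$.
The first term leads to $R_e$, and the second to $(v_e(w),w)$.
\item
\emph{The phase is open and its exit is $e\in E_3$.}
By (L.3), this occurs together with target $w$ with probability $f_K(w)(m(e)-\alpha d_w(e))$.
The backups are then overwritten by $w$, and the result is $(v_e(w),w)$.
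\end{itemize}
Adding the four cases, we obtain for every final view $v$ and every output $w$,
\begin{equation}
\label{equ:recursion}
R_g(v,w)=\sum_{e\in E_1\cup E_2}m(e)R_e(v,w)+f_K(w)G_w(v),
\end{equation}
where
\[ G_w:=\sum_{e\in E_3}m(e)\delta_{v_e(w)}-\alpha\sum_{e\in E_2\cup E_3}d_w(e)\delta_{v_e(w)}+\alpha a(w)\delta_{v_g(w)}. \]
The signed measure $G_w$ does not depend on $x_H$. By Eq.~\eqref{equ:cancel}, its mass does not depend on $w$.

\medskip
\noindent\textbf{Step 3: The distribution $R_g$ can be explained by a single query.}

Call a pair $(y,w)\in X_C\times W$ \emph{feasible} if $f(w\mid x_H,y)>0$ for some $x_H$.
Let $Y_K$ be the set of all $y\in X_C$ that agree with the registered inputs on $K\cap C$.
Then $1/|Y_K|\geq\lambda$, and
\begin{equation}
\label{equ:average}
f_K(w)=\frac1{|Y_K|}\sum_{y\in Y_K}f(w\mid x_H,y).
\end{equation}
We prove by induction on $k=|K|$ that for all feasible pairs there are \emph{nonnegative} measures $Q^g_{y,w}$ on final views, which do not depend on $x_H$ and satisfy the following conditions.
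\begin{itemize}
\item[(Q.1)] $R_g(v,w)=\sum_yf(w\mid x_H,y)Q^g_{y,w}(v)$ for every $x_H$, where the sum is over those $y$ for which $(y,w)$ is feasible.
\item[(Q.2)] The mass of $Q^g_{y,w}$ does not depend on $w$.
\item[(Q.3)] $Q^g_{y,w}(v_g(w))\geq\lambda\alpha_k$ whenever $y\in Y_K$.
\end{itemize}
If $k=1$, then $K=H$, the view $g$ is final, and the output has distribution $f_K$. We take $Q^g_{y,w}:=\delta_g/|X_C|$.

For $k\geq2$, every exit in $E_1\cup E_2$ begins a phase with $k-1$ players. (These sets are empty if $K=H$.) Define
\begin{equation}
\label{equ:Q}
Q^g_{y,w}:=\sum_{e\in E_1\cup E_2}m(e)Q^e_{y,w}+\frac{\one_{\{y\in Y_K\}}}{|Y_K|}\,G_w.
\end{equation}
Condition (Q.1) follows from Eqs.~\eqref{equ:recursion} and~\eqref{equ:average}.
Condition (Q.2) holds because the mass of $G_w$ does not depend on $w$.

Nonnegativity is clear when $y\notin Y_K$, so let $y\in Y_K$.
Since $(y,w)$ is feasible, Eq.~\eqref{equ:support} applies to every $L\in\calA$.
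Hence Theorem~\ref{theorem:lottery} applies to the coins in $\calA$ with $\gamma=\gamma_k$, and (L.1) yields
\begin{equation}
\label{equ:small}
\alpha|d_w(e)|\leq\frac{\alpha_k}{\gamma_k}\,m(e)=\lambda\alpha_{k-1}m(e).
\end{equation}
For $e\in E_3$, Eq.~\eqref{equ:small} shows that the two terms of $G_w$ that correspond to $e$ have a nonnegative sum.
For $e\in E_2$, let $K'\subset K$ be the active set after $e$. Then $y\in Y_{K'}$, so by (Q.3) for $e$ and Eq.~\eqref{equ:small},
\[ m(e)Q^e_{y,w}-\frac{\alpha d_w(e)}{|Y_K|}\,\delta_{v_e(w)}\geq0. \]
The remaining terms in Eq.~\eqref{equ:Q} are nonnegative.
Thus $Q^g_{y,w}$ is nonnegative, and it is bounded below by each of these remaining terms.

It remains to verify (Q.3).
If $a(w)=1$, the last term of $G_w$ gives $Q^g_{y,w}(v_g(w))\geq\alpha_k/|Y_K|\geq\lambda\alpha_k$.
If $a(w)=0$, let $e\in E_1$ be the exit in which the adversary sees $w_\calA$ and vetoes.
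Then $v_e(w)=v_g(w)$ and $m(e)=\Phi_\calA(w_\calA)\geq\gamma_k$. By (Q.3) for $e$,
\[ Q^g_{y,w}(v_g(w))\geq\gamma_k\lambda\alpha_{k-1}=\alpha_k\geq\lambda\alpha_k. \]
The induction is complete.

\medskip
\noindent\textbf{Step 4: The simulator.}

During registration the adversary sees only values that are generated from corrupted inputs.
Hence the view $g$ at the beginning of the first phase has a distribution $\pi$ that does not depend on $x_H$.
Given $g$, the backups of the coalitions that contain $H$ are independent draws from their coins.
Set $Q_{y,w}:=\sum_g\pi(g)Q^g_{y,w}$, and denote its mass by $q_y$.
By (Q.1), the modified mechanism yields $(v,w)$ with probability
\begin{equation}
\label{equ:ideal}
\sum_yf(w\mid x_H,y)Q_{y,w}(v).
\end{equation}

For $z\in X_H$, let Draw$(z)$ be the following procedure.
Run the modified mechanism against the adversary, with honest inputs $z$, to obtain $(v,w)$.
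Then choose $y$ with probability proportional to $f(w\mid z,y)Q_{y,w}(v)$.
The procedure returns $(y,w,v)$ with probability $f(w\mid z,y)Q_{y,w}(v)$. In particular, it returns $y$ with probability $q_y$, for every $z$.

The simulator runs Draw$(z)$ for an arbitrary $z$, submits the resulting $y$, and receives $w$.
It then picks $z'$ with $f(w\mid z',y)>0$, repeats Draw$(z')$ until the first two coordinates of the result are $(y,w)$, and produces the third coordinate.
Given $(y,w)$, this view has distribution $Q_{y,w}/q_y$. The simulation therefore reproduces Eq.~\eqref{equ:ideal} exactly.

Each repetition succeeds with probability at least $q_y\lambda|X|$, so the expected number of repetitions is at most $|X_C|/(\lambda|X|)\leq1/\lambda$.
We stop after $\lceil T/\lambda\rceil$ repetitions, which by Markov's inequality adds at most $1/T$ to the error.
Together with Step~1, the error is at most $2n/(\gamma_nT)$, and the stated bound follows from Eq.~\eqref{equ:gamma}.

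Finally, we bound the number of steps for fixed $n$.
The lottery $\mu^w$ has at most $(|W|+1)^{2^n}$ outcomes.
To compute $Q_{y,w}(v)$ for a view $v$ that occurs in the mechanism, we follow Eq.~\eqref{equ:Q}.
Only exits that are initial segments of $v$ contribute: at most one from $E_1\cup E_2$ and at most $T$ from $E_3$.
For such an exit $e$ with $t$ stages, $P_\vartheta(e)$ is a product of $t$ values of $N(\cdot\mid\vartheta)$, multiplied by $\prob(\tau>t)$ if $e$ ends with a veto and by $\prob(\tau=t+1)$ otherwise.
The recursion has depth at most $n$, so the computation takes polynomial time.
\end{proof}

\section{Partial Fairness in Multiparty Computation}
\label{section:protocol}

We now remove the device and allow private outputs.
The players communicate in synchronous rounds, over private channels and a broadcast channel.
The adversary corrupts a set $C\subsetneq I$ in advance, may deviate arbitrarily, and sees the messages sent to him in a round before sending his own.
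The players and the adversary run in time polynomial in a security parameter $\kappa$.

A \emph{functionality with private outputs} $F$ assigns to each $x\in X$ a distribution on a finite set $W=\times_{i\in I}W_i$; player $i$ is to receive coordinate $i$.
Its \emph{size} is $M:=|X|\cdot|W|/p$, where $p$ is the smallest positive probability that appears in $F$.
The functionality may depend on $\kappa$. We call it \emph{small} if $M$ is polynomially bounded and its table is rational and computable in polynomial time.
Every fixed finite functionality with rational probabilities is small.

In the \emph{ideal execution}, a simulator chooses the inputs of the corrupted players, a trusted party evaluates $F$ and delivers all the outputs, and the simulator produces a view from the outputs of the corrupted players.
The following definition is that of Gordon and Katz (2012).

\begin{definition}
A protocol \emph{computes $F$ with error $\ep$} if for every polynomial-time adversary there is a polynomial-time simulator with the following property.
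For all inputs and auxiliary inputs, no polynomial-size circuit distinguishes the joint distribution of the view and the honest outputs in the protocol from that in the ideal execution
with advantage greater than $\ep$ plus a negligible function of $\kappa$.
\end{definition}

Security \emph{with identifiable abort} is a weaker requirement, in which the error is negligible but the ideal execution is unfair.
After seeing the outputs of the corrupted players, the simulator may name one of these players. The honest players then receive that name instead of their outputs.

\begin{assumption}
\label{assumption}
One-way functions exist. There is a constant $d$ such that every polynomial-time randomized functionality of at most $n$ players
has a $d$-round protocol that is secure with identifiable abort against any number of corruptions.
\end{assumption}

Protocols of this kind are also used in the earlier work on the problem, and they exist under standard cryptographic assumptions; see Beimel, Omri, and Orlov (2010) and Ciampi, Ravi, Siniscalchi, and Waldner (2022).
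We will use two further known results.
One-way functions yield signature schemes that are existentially unforgeable under chosen-message attacks (Rompel, 1990).
Sequential calls to a trusted party may be replaced by secure protocols for the same functionalities, in the sense that every attack on the resulting protocol is computationally indistinguishable from some efficient attack on the original one (Canetti, 2000).

\begin{theorem}
\label{theorem:protocol}
Fix $n\geq2$ and suppose that Assumption~\ref{assumption} holds.
Let $F$ be a small $n$-player functionality of size $M$, and let $r\geq4dn$ be polynomially bounded and efficiently computable.
Then there is a protocol with at most $r$ rounds that computes $F$, against any number of corruptions, with error
\[ \frac{4dn^2(2M)^{2^{n^2}}}{r}. \]
In particular, every fixed finite functionality with rational probabilities can be computed with error $O(1/r)$.
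\end{theorem}

\begin{proof}
We first reduce to a common output.
Identify each $W_i$ with a cyclic group.
Let $f$ be the functionality in which player $i$ has input $(x_i,u_i)\in X_i\times W_i$, and the common output is $(w_i+u_i)_{i\in I}$, where $w$ is drawn from $F(\cdot\mid x)$.
For this functionality $\lambda=1/M$.
To compute $F$, each player chooses $u_i$ uniformly, takes part in a computation of $f$, and subtracts $u_i$ from coordinate $i$ of the result.
A simulator for $f$ yields a simulator for $F$ with the same error:
when the former submits $(y,u_C)$, the latter submits $y$, receives $w_C$, and returns $w_C+u_C$ together with independent uniform values in the honest coordinates.
It therefore suffices to compute $f$.

Take the mechanism of Theorem~\ref{theorem:mechanism} with $T:=\lfloor r/(dn)\rfloor-1$. Then $T\geq2$ and $T\geq r/(2dn)$.
We represent the content of a box owned by $L$ as the xor of random shares, one for each member of $L$.
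Each call is replaced by the following functionality, which the active players evaluate with identifiable abort.
\begin{itemize}
\item[(P.1)]
Each active player supplies his signed shares of the boxes that the call reads, or, in registration, his input.
The signatures are checked against the verification keys of the calls that wrote these boxes.
If a check fails, everybody receives the name of the first player whose check failed, and nothing else.
\item[(P.2)]
Otherwise, the functionality reconstructs the contents, applies the rule of the call, and splits the proposed contents into shares.
It generates a new key pair and signs every triple (player, box, share).
Each active player receives the verification key and his own signed shares.
\end{itemize}
When the honest players receive a name, either from (P.1) or through an abort, they treat it as a veto in the name of that player.
An honest player is never named.
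The honest players agree on the past vetoes and on the verification keys, so they agree on the functionality to be evaluated next.
Rational probabilities are sampled to within $2^{-\kappa}$, which has a negligible effect, both here and in the simulator.
The protocol has at most $dn(T+1)\leq r$ rounds.

By the composition theorem, we may assume that each evaluation is carried out by a trusted party with identifiable abort.
Given an adversary $B$ in this setting, we define an efficient adversary $B'$ for the mechanism, who runs $B$ internally and forwards the inputs that $B$ submits in registration.
If in some call $B$ supplies an invalid signature, then $B'$ gives him the answer prescribed by (P.1), ignores the proposal, and vetoes in the name of the player who would be removed.
Otherwise, $B'$ prepares the outputs of (P.2).
For a box owned by a subset of $C$, he sees the proposed content and splits it into shares.
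For any other box, the corrupted players' shares are uniform and independent of the content, and he draws them himself.
He generates the keys and the signatures, hands the outputs to $B$, and approves or vetoes as $B$ does.

The two executions give the same joint distribution of the view of $B$ and the honest outputs, unless $B$ supplies a valid signature on a share other than the one he was given.
Such a signature is a forgery under one of polynomially many keys, so this event has negligible probability.
The view of $B$ is efficiently computable from that of $B'$.
Theorem~\ref{theorem:mechanism}, applied to $B'$, now provides a polynomial-time simulator whose error, up to a negligible term, is at most
\[ \frac{2n(2M)^{2^{n^2}}}{T}\leq\frac{4dn^2(2M)^{2^{n^2}}}{r}, \]
as required.
\end{proof}

\bigskip

The dependence on $r$ in Theorem~\ref{theorem:protocol} cannot be improved.
Cleve (1986) proved that if the outputs in an efficient $r$-round two-player coin-flipping protocol agree with probability at least $\frac12+\eta$,
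then one of the players can efficiently bias the output of the other by $\Omega(\eta/r)$.
Suppose that an $r$-round protocol computes the xor of $n$ bits with error $\ep\leq\frac14$.
Run it on uniform inputs, and regard players $2,\ldots,n$ as a single player, whose output is that of player~2.
Up to negligible terms, the two outputs agree with probability at least $\frac34$, and neither side can bias the output of the other by more than $\ep$.
It follows that $\ep=\Omega(1/r)$.

\end{document}
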